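\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\def\e{\mathrm{e}}
\def\Z{\mathbb Z}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\otheta}{\overline{\theta}}
\DeclareMathOperator{\hdeg}{hdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\setlength{\baselineskip}{15pt}

\title[The first Euler characteristics versus the ranks]{The first Euler characteristics versus the ranks:\\ local domains without lim Cohen-Macaulay sequences}
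\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\em Mathematics Subject Classification:} 13H15, 13C14, 13D22, 14J60.}

\begin{abstract}
We construct complete normal local domains $A$ with algebraically closed residue field over which the first Euler characteristic satisfies $\chi_1(Q;M)\ge \eps\cdot\rank_AM$ for all finitely generated modules $M$ and all parameter ideals $Q$, with one constant $\eps>0$. They exist in equal characteristic zero in every dimension $d\ge 3$, and in every mixed characteristic in every dimension $d\ge4$. This disproves the conjecture of Bhatt, Hochster, and Ma on the existence of lim Cohen-Macaulay sequences, even in its weak form. We also give domains over which the homological degree of every module of maximal dimension exceeds its multiplicity by a factor exponential in the dimension.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

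\section{Introduction}

The first Euler characteristic and the homological degree of Vasconcelos \cite{V} both measure how far a module is from being Cohen-Macaulay. Goto and Ozeki \cite{GO} determined when the two measures agree. In this paper we ask how small they can be made when the ring is fixed and the module varies. We show that in characteristic zero the ring alone can force them to be at least a fixed multiple of the rank.

We need some notation. Let $(A,\m)$ be a Noetherian local domain with $d=\dim A>0$, let $Q=(a_1,\ldots,a_d)$ be a parameter ideal, and let $M$ be a finitely generated $A$-module. We write $\ell_A(-)$ for length, $\nu_A(-)$ for the least number of generators, and $\rmH_i(Q;M)$ for Koszul homology. By Serre \cite{Se}, the first Euler characteristic satisfies
$$\chi_1(Q;M):=\sum_{i\ge1}(-1)^{i-1}\ell_A(\rmH_i(Q;M))=\ell_A(M/QM)-\e_Q^0(M)\ge0,$$
where $\e^0_Q(M)=\e_Q^0(A)\rank_AM$ is the multiplicity. When $\rank_AM>0$, it vanishes exactly when $M$ is Cohen-Macaulay. If moreover $A$ is complete with infinite residue field, then
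\begin{equation}\label{hdeg}
\chi_1(Q;M)\le \hdeg_Q(M)-\e_Q^0(M)
\end{equation}
by \cite[Theorem 7.2]{GhGHOPV}. Here $\hdeg_Q(M)$ is the homological degree, which depends only on the integral closure of $Q$ (see \cite[Section 2]{GO}).

Hochster's small Cohen-Macaulay conjecture \cite{Ho1} predicted that over a complete local domain both sides of \eqref{hdeg} vanish for some $M$ of positive rank. A three-dimensional counterexample over $\mathbb C$ was recently given in \cite{O}. For the main applications, however, it suffices that the Koszul homology vanish asymptotically, in the following sense.

\begin{defn}[\cite{BHM,Ho2,Ma}]
A sequence $\{M_n\}$ of finitely generated $A$-modules of dimension $d$ is {\em lim Cohen-Macaulay} if $\ell_A(\rmH_i(Q;M_n))/\nu_A(M_n)\to0$ for all $i\ge1$. It is {\em weakly lim Cohen-Macaulay} if $\chi_1(Q;M_n)/\nu_A(M_n)\to0$.
\end{defn}

Neither condition depends on $Q$, and the first implies the second. Bhatt, Hochster, and Ma proved that every complete local domain of prime characteristic with perfect residue field has a lim Cohen-Macaulay sequence. They showed that such sequences yield big Cohen-Macaulay modules, and that their existence in mixed characteristic implies the positivity of Serre's intersection multiplicities. They conjectured that every complete local domain with algebraically closed residue field has a lim Cohen-Macaulay sequence (see \cite{Ho2,BHM}). Our first main result disproves this.

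\begin{thm}\label{thm1}
Let $k$ be an algebraically closed field. Let $d\ge3$ if $\operatorname{char}k=0$, and let $d\ge4$ if $\operatorname{char}k>0$. Then there are a complete normal local domain $A$ of characteristic zero, with dimension $d$ and residue field $k$, and a real number $\eps>0$ such that
$$\chi_1(Q;M)\ge\eps\cdot\rank_AM$$
for all parameter ideals $Q$ of $A$ and all finitely generated $A$-modules $M$. For this ring the following assertions hold.
\begin{itemize}
\item[$(\mathrm{i})$] $A$ has no weakly lim Cohen-Macaulay sequence.
\item[$(\mathrm{ii})$] $\hdeg_I(M)-\e_I^0(M)\ge\eps\cdot\rank_AM$ for all $\m$-primary ideals $I$ and all $M$ of dimension $d$.
\end{itemize}
\end{thm}

In dimension at most two the normalization of a complete local domain is a Cohen-Macaulay module. So, apart from mixed characteristic in dimension three, which we do not treat, Theorem \ref{thm1} and \cite{BHM} decide the conjecture for each characteristic and each dimension.

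Theorem \ref{thm1} is deduced from a criterion for cones over surfaces, which is our second main result. To state it we set
$$\eps(A)=\inf\frac{\chi_1(Q;M)}{\rank_AM},$$
where $Q$ runs over all parameter ideals and $M$ over all finitely generated modules of positive rank.

\begin{thm}\label{thm2}
Let $X$ be a smooth, geometrically connected, projective surface over a field of characteristic zero, and let $H$ be an ample and globally generated divisor on $X$. Set $A=\prod_{n\ge0}\rmH^0(X,\calO_X(nH))$. If
$$K_X^2-8\chi(\calO_X)>H^2,$$
then $\eps(A)>0$.
\end{thm}

Theorem \ref{thm2} has two further consequences. There are a constant $c>1$ and domains of dimension $3m$, for all $m\ge 1$, over which $\hdeg_\m(M)\ge c^m\e_\m^0(M)$ for every $M$ of positive rank (Corollary \ref{exp}). Also, Ma's existence theorem for weakly lim Ulrich sequences over standard graded domains \cite{Ma} fails in characteristic zero (Corollary \ref{standard}).

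Let us say which ideas are borrowed. The use of Bogomolov's inequality on a surface with $K_X^2-8\chi(\calO_X)>H^2$ as an obstruction is not ours. To the best of our knowledge it goes back to Beauville in the case of Ulrich bundles (for which see \cite{Be}), and it is also the mechanism behind \cite{O}. Improving a module by elementary modifications follows Langton \cite{La} and Chen and Sun \cite{CS}. Theorem \ref{sections} was suggested by wall-crossing bounds for global sections such as those of \cite{FL}. Our surfaces come from the construction of Kodaira \cite{K} and Atiyah \cite{A}. No result of \cite{O} is used.

The theorem of \cite{O} says that $\chi_1(Q;M)\neq0$ for each $M$ of positive rank, and a uniform bound does not follow from this. The difficulty is that $\chi_1$ does not control Chern classes. Over a Noether normalization, a single relation of very high order contributes only $1$ to $\chi_1$, but it changes the Chern classes of the associated sheaf by an arbitrarily large amount. We therefore convert Bogomolov's inequality into a bound for global sections, valid beyond a slope that is independent of the rank. This bound controls Hilbert functions in a fixed finite range, where relations of high order play no role.

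Section 2 collects lemmas on Euler characteristics and colengths. Section 3 contains the bound for global sections and its consequence for graded modules. In Section 4 we prove Theorem \ref{thm2} (Theorem \ref{main}) and give surfaces satisfying its hypothesis. Theorem \ref{thm1} and the two corollaries are proved in Section 5.

Throughout, modules are finitely generated, sheaves are coherent, and $[x]_+=\max\{x,0\}$.

\section{Preliminaries}

The results of this section are elementary and essentially known. We prove them in the form needed later.

\begin{lem}\label{formula}
Let $a_1,\ldots,a_d$ be a system of parameters of a Noetherian local ring $(A,\m)$ and let $M$ be an $A$-module. Set $\q=(a_1,\ldots,a_{d-1})$ and $L=\rmH^0_\m(M/\q M)$. Then
$$\chi_1(a_1,\ldots,a_d;M)=\ell_A((0):_La_d)+\sum_\p\ell_A(A/[\p+(a_d)])\,\chi_1(a_1,\ldots,a_{d-1};M_\p),$$
where $\p$ runs over the finitely many primes with $\q\subseteq\p\ne\m$.
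\end{lem}

\begin{proof}
For an $A/\q$-module $N$ the associativity formula gives
$$\chi(a_d;N):=\ell_A(N/a_dN)-\ell_A((0):_Na_d)=\sum_\p\ell_A(A/[\p+(a_d)])\,\ell_{A_\p}(N_\p).$$
Set $N_i=\rmH_i(a_1,\ldots,a_{d-1};M)$. The Koszul complex of $a_1,\ldots,a_d$ on $M$ has Euler characteristic $\sum_{i\ge0}(-1)^i\chi(a_d;N_i)$. Subtracting this from $\ell_A(N_0/a_dN_0)$ gives the formula, since $(0):_{N_0}a_d\subseteq L$.
\end{proof}

\begin{lem}\label{change}
Let $(A,\m)$ be a Noetherian local domain.
\begin{itemize}
\item[$(1)$] If $A\to B$ is a flat local homomorphism to a Noetherian local domain with maximal ideal $\m B$, then $\eps(A)\ge\eps(B)$.
\item[$(2)$] If $A$ is catenary and $\p\neq(0)$ is a prime with $A/\p$ regular, then $\eps(A)\ge\eps(A_\p)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) The functor $B\otimes_A-$ preserves lengths, ranks, and Koszul homology.

(2) A regular system of parameters of $A/\p$ gives a chain of primes from $\p$ to $\m$, and by localizing along it we may assume that $A/\p$ is a discrete valuation ring. Let $Q$ be a parameter ideal. Its image in $A/\p$ is principal, so we can write $Q=(a_1,\ldots,a_d)$ with $a_1,\ldots,a_{d-1}\in\p$. These $d-1$ elements form a system of parameters of $A_\p$. All terms in Lemma \ref{formula} are non-negative, whence
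$$\chi_1(Q;M)\ge\chi_1(a_1,\ldots,a_{d-1};M_\p)\ge\eps(A_\p)\rank_AM.\qedhere$$
\end{proof}

The next lemma is a form of Macaulay's estimate for the growth of Hilbert functions.

\begin{lem}\label{macaulay}
Let $A$ be a complete local ring with coefficient field $k$, and let $Q=(a_1,a_2,a_3)$ be an $\m$-primary ideal. Let $U\subseteq M$ be $A$-modules with $\ell_A(M/U)<\infty$, and set $a=\ell_A(M/QM)$. Then there are real numbers $0\le h_j\le a$ $(j\ge0)$, almost all zero, such that
\begin{align*}
\ell_A(M/U)&=\sum_{j\ge0}h_j\binom{j+2}{2},\\
\ell_A(M/Q^NU)&\le a\binom{N+2}{3}+\sum_{j\ge0}h_j\binom{j+N+2}{2}\quad\text{for all }N\ge0.
\end{align*}
\end{lem}

\begin{proof}
Let $P=k[x_1,x_2,x_3]$. We first show that every subspace $L\subseteq P_j^{\oplus a}$ satisfies
\begin{equation}\label{lym}
\dim_k(P_NL)\Big/\binom{j+N+2}{2}\ \ge\ \dim_kL\Big/\binom{j+2}{2}.
\end{equation}
It suffices to treat $N=1$. Passing to initial terms, we may assume that $a=1$ and that $L$ is spanned by monomials. Give the pair $(x^\alpha,x_ix^\alpha)$ the weight $\alpha_i+1$. The pairs starting at a given monomial of degree $j$ have total weight $j+3$, and those ending at a given monomial of degree $j+1$ have total weight $j+1$. Hence $(j+3)\dim_kL\le(j+1)\dim_kP_1L$, which is \eqref{lym}.

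Let $S=k[[x_1,x_2,x_3]]$, with maximal ideal $\n$, act on $M$ through $x_i\mapsto a_i$. Choose a surjection $F=S^{\oplus a}\to M$. Let $\widetilde U\subseteq F$ be the preimage of $U$, and let $U^*\subseteq P^{\oplus a}$ be its module of $\n$-adic initial forms. Define $h_j$ by $\dim_k(P^{\oplus a}/U^*)_j=h_j\binom{j+2}{2}$. The first formula is then clear. The initial forms of degree $j+N$ of $\n^N\widetilde U$ include $P_NU^*_j$, and $F/\n^N\widetilde U$ maps onto $M/Q^NU$. So the second formula follows from \eqref{lym}.
\end{proof}

\section{Relation between the global sections and the slopes}

In this section $k$ is an algebraically closed field of characteristic zero, $X$ is a smooth connected projective surface over $k$, and $H$ is an ample and globally generated divisor. We write $E(n)=E\otimes\calO_X(nH)$ and $\omega=\calO_X(K_X)$, and we set
$$e=H^2,\qquad \kappa=\frac{K_X\cdot H}{2e},\qquad \sigma=K_X^2-8\chi(\calO_X),\qquad q=h^1(\omega),$$
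$$\theta(t)=\frac e2(t-\kappa)^2-\frac\sigma8,\qquad \Delta(t)=\theta(t+1)-\theta(t).$$
Let $R=\bigoplus_{n\ge0}\rmH^0(X,\calO_X(n))$ and $\rho_n=\dim_kR_n$. By the Riemann-Roch theorem,
\begin{equation}\label{rho}
\rho_n=\frac e2n^2-e\kappa n+O(1)=\theta(n)+O(1).
\end{equation}
We call $e,\kappa,\sigma,q$, and the sequence $\{\rho_n\}$ the {\em numerical data} of $(X,H)$. The constants chosen in Sections 3 and 4 depend on $(X,H)$ only through these data.

For a sheaf $E$ we set $\deg E=c_1(E)\cdot H/e\in\frac1e\Z$. If $\rank E>0$, its slope is $\mu(E)=\deg E/\rank E$. Thus $\mu(\calO_X(n))=n$ and $\mu(\omega)=2\kappa$. Semistable always means torsion-free and slope semistable. By the {\em factors} and the {\em slopes} of a torsion-free sheaf we mean those of its Harder-Narasimhan filtration \cite[Section 1.6]{HL}.

The following fact is the essential use of characteristic zero.

\begin{fact}\label{bogomolov}
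If $E$ is semistable of rank $r$ and slope $\mu$, then $\chi(E)\le r\,\theta(\mu)$.
\end{fact}

\begin{proof}
Bogomolov's inequality \cite[Theorem 3.4.1]{HL} states that $2rc_2(E)\ge(r-1)c_1(E)^2$, that is, $\mathrm{ch}_2(E)\le c_1(E)^2/2r$. Set $D=c_1(E)/r-K_X/2$. The Riemann-Roch theorem gives $\chi(E)/r\le D^2/2-\sigma/8$, and the Hodge index theorem gives $D^2\le(D\cdot H)^2/e=e(\mu-\kappa)^2$.
\end{proof}

The main result of this section replaces $\chi$ by $h^0$. Unlike the Le Potier-Simpson estimate \cite[Section 3.3]{HL}, it has no error term depending on the rank.

\begin{thm}\label{sections}
There is a real number $t_0>\max\{\kappa,0\}$ with $\theta(t_0)>0$ such that
$$h^0(E)\le\theta(\max\{\mu(E),t_0\})\cdot\rank E$$
for every semistable sheaf $E$ on $X$.
\end{thm}

Its proof starts from a rough bound.

\begin{lem}\label{rough}
Let $b\ge0$ be an integer and let $E$ be a torsion-free sheaf whose slopes are at most $b$. Then $h^0(E)\le(b+1)(eb+1)\rank E$.
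\end{lem}

\begin{proof}
Let $E'\subseteq E$ be the subsheaf generated by the global sections. A general $C\in|H|$ is a smooth connected curve along which $E'$ is locally free. The bundle $E'|_C$ is globally generated, so it contains a trivial bundle of the same rank, with cokernel of length $e\deg E'\le eb\rank E$. Hence $h^0(E'|_C)\le(eb+1)\rank E$, and
$$h^0(E)=h^0(E')\le h^0(E(-1))+(eb+1)\rank E.$$
Apply this to $E,E(-1),\ldots,E(-b)$, and note that $h^0(E(-b-1))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sections}]
Fix an integer $b\ge0$ with $b>2\kappa$. By Lemma \ref{rough} there is $c>0$ such that $h^0(F)\le c\rank F$ for every torsion-free $F$ with slopes at most $b+1$. Choose $t_0\ge b+2$ so that
$$\lambda(t):=\frac{\theta(t)}{t-b}\ \ge\ \max\{\theta(b+1),\,2e(c+q)\}\quad\text{for all }t\ge t_0.$$
Fix $t\ge t_0$ and write $\lambda=\lambda(t)$. Let $\mathcal C$ consist of the zero sheaf and the torsion-free sheaves with all slopes in $[b+1,t]$. The function $\delta(E)=\deg E-b\rank E$ is additive and takes values in $\frac1e\Z$, and $\delta(E)\ge\rank E$ for $E\in\mathcal C$. We claim that
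\begin{equation}\label{claim}
h^0(E)\le\lambda\,\delta(E)\quad\text{for all }E\in\mathcal C.
\end{equation}
We argue by induction on $e\,\delta(E)$, the case $E=0$ being trivial.

Suppose that $h^1(E)=0$. The inequality $\theta(\mu)\le\lambda(\mu-b)$ holds at $\mu=b+1$ and at $\mu=t$, hence on $[b+1,t]$ by convexity. Applying Fact \ref{bogomolov} to the factors of $E$, we get $h^0(E)\le\chi(E)\le\lambda\,\delta(E)$.

Suppose that $h^1(E)\ne0$. By Serre duality $\Ext^1(E,\omega)\neq0$, so there is a non-split exact sequence
$$0\to\omega\to F\to E\to0.$$
The sheaf $F$ is torsion-free with slopes at most $t$. Let $F'$ be the term of its Harder-Narasimhan filtration made of the factors of slope at least $b+1$, and set $F''=F/F'$. Then $F'\in\mathcal C$, and $F''$ is torsion-free with slopes less than $b+1$.

If $F''=0$, then $F\in\mathcal C$ and $\delta(F)=\delta(E)-(b-2\kappa)\le\delta(E)-1/e$. By induction,
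$$h^0(E)\le h^0(F)+q\le\lambda\,\delta(E)-\lambda/e+q\le\lambda\,\delta(E).$$

Let $F''\ne0$. Because of its slopes, $F''$ is not a quotient of $E$. So the map $\omega\to F''$ is nonzero, and hence injective. Setting $Z=F''/\omega$, we obtain an exact sequence
$$0\to F'\to E\to Z\to0,$$
and $Z\ne0$ because the extension does not split. If $\rank Z>0$, then $\delta(Z)\ge\rank Z$, since $Z$ is a quotient of $E$. If $\rank Z=0$, then the support of $Z$ has dimension one. Indeed, otherwise $\omega\subseteq F''\subseteq (F'')^{\vee\vee}=\omega$ and $Z=0$. So in this case $\delta(Z)=\deg Z\ge1/e$. In both cases
$$\rank F''=\rank Z+1\le2e\,\delta(Z),$$
and therefore
$$h^0(Z)\le h^0(F'')+q\le(c+q)\rank F''\le\lambda\,\delta(Z).$$
As $\delta(F')<\delta(E)$, induction gives $h^0(F')\le\lambda\,\delta(F')$. Adding the two inequalities proves \eqref{claim}.

Now let $E$ be semistable of slope $\mu$. If $\mu\ge b+1$, then \eqref{claim} with $t=\max\{\mu,t_0\}$ gives $h^0(E)\le\lambda(t)(\mu-b)\rank E\le\theta(t)\rank E$. If $\mu<b+1$, then $h^0(E)\le c\rank E\le\theta(t_0)\rank E$.
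\end{proof}

From now on we fix $t_0$ and set $\otheta(t)=\theta(\max\{t,t_0\})$. This function is positive, non-decreasing, and convex.

Let $G$ be a graded $R$-module generated by $G_0$. It contains a free submodule of the same rank generated in degree zero, so
\begin{equation}\label{free}
\dim_kG_n\ge\rho_n\rank_RG\quad\text{for all }n\ge0.
\end{equation}
For $t\ge t_0$ we set
$$\gamma_G(t)=\max_{W}\ \{\theta(t)\rank_R(G/RW)-\dim_k(G_0/W)\},$$
where $W$ runs over the subspaces of $G_0$. Note that $0\le\gamma_G(t)\le\theta(t)\rank_RG$. When $\gamma_G(t)=0$, we can improve \eqref{free} by a term linear in $n$.

\begin{prop}\label{growth}
For each $t>t_0$ there is a constant $C\ge0$ with the following property. If $G$ is a graded $R$-module of rank $r$ which is generated by $G_0$ and satisfies $\gamma_G(t)=0$, then
$$\dim_kG_n\ge r\rho_n+en\left((t+1)r-\frac{\gamma_G(t+1)}{\Delta(t)}\right)-C\dim_kG_0$$
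for all $n\ge0$.
\end{prop}

\begin{proof}
Write $\Delta=\Delta(t)>0$ and set
$$c=\frac{t\Delta}{\theta(t)-\theta(t_0)},\qquad s=\frac{\theta(t+1)+c\,\theta(t)}{\Delta}.$$
We have
\begin{equation}\label{pointwise}
[\theta(t+1)-\otheta(\mu)]_++c\,[\theta(t)-\otheta(\mu)]_+\ge\Delta\cdot(t+1-\mu)\quad\text{for all }\mu\ge0.
\end{equation}
Indeed, this is trivial for $\mu\ge t+1$, and it follows from the convexity of $\theta$ for $t\le\mu\le t+1$. For $0\le\mu<t$ the first term is at least $\Delta$. The second is then at least $\Delta\cdot(t-\mu)$, because the convexity of $\otheta$ gives $\theta(t)-\otheta(\mu)\ge(t-\mu)(\theta(t)-\theta(t_0))/t$.

Let $w=\dim_kG_0$, and let $J$ be the kernel of $G_0\otimes_kR\to G$. Let $\calK\subseteq G_0\otimes_k\calO_X$ be the associated subsheaf, that is, the sum of the images of the sheaves $J_n\otimes_k\calO_X(-n)$. Then $\rank\calK=w-r$ and $J_n\subseteq\rmH^0(\calK(n))$. Let the factors of $\calK$ have ranks $l_j$ and slopes $-\alpha_j$. All $\alpha_j$ are non-negative, since $G_0\otimes\calO_X$ is semistable of slope zero. We consider the truncated degree
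$$y=\sum_jl_j\min\{\alpha_j,s\}.$$
By \eqref{rho} there is $C\ge0$, independent of $G$, such that $\rho_n-\otheta(n-v)\ge env-C$ for all $n\ge0$ and $0\le v\le s$. Applying Theorem \ref{sections} to the factors of $\calK(n)$, we get
$$\dim_kG_n\ge w\rho_n-\sum_jl_j\,\otheta(n-\min\{\alpha_j,s\})\ge r\rho_n+eny-Cw.$$
It remains to show that
\begin{equation}\label{ybound}
\gamma_G(t+1)\ge\Delta\cdot((t+1)r-y).
\end{equation}

Let $\calK'\subseteq\calK$ be the term of the Harder-Narasimhan filtration made of the factors with $\alpha_j\le s$, and set $m=\rank\calK/\calK'$. Let $E$ be the quotient of $(G_0\otimes\calO_X)/\calK'$ by its torsion, and let the factors of $E$ have ranks $r_i$ and slopes $\mu_i$. Since $E$ is globally generated, all $\mu_i$ are non-negative. Moreover
\begin{equation}\label{rankdeg}
\sum_ir_i=r+m,\qquad\sum_ir_i\mu_i\le-\deg\calK'=y-sm.
\end{equation}

For $u\in\{t,t+1\}$ let $E_u$ be the quotient of $E$ made of the factors of slope less than $u$, and let $W_u$ be the kernel of $G_0\to\rmH^0(E_u)$. By Theorem \ref{sections},
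$$\dim_k(G_0/W_u)\le\sum_{\mu_i<u}r_i\,\otheta(\mu_i).$$
The module $G/RW_u$ has the same rank as $(G_0\otimes\calO_X)/(\calK+W_u\otimes\calO_X)$, while $E_u$ is a quotient of $(G_0\otimes\calO_X)/(\calK'+W_u\otimes\calO_X)$. Hence $\rank_R(G/RW_u)\ge\rank E_u-m$, and
$$\gamma_G(u)\ge\sum_ir_i\,[\theta(u)-\otheta(\mu_i)]_+-m\,\theta(u).$$
Combining this with $\gamma_G(t)=0$, \eqref{pointwise}, and \eqref{rankdeg}, we obtain
\begin{align*}
\gamma_G(t+1)&=\gamma_G(t+1)+c\,\gamma_G(t)\\
&\ge\Delta\cdot\big((t+1)(r+m)-y+sm\big)-m\big(\theta(t+1)+c\,\theta(t)\big)\\
&=\Delta\cdot\big((t+1)(r+m)-y\big)
\end{align*}
by the choice of $s$. This proves \eqref{ybound}.
\end{proof}

\section{The first Euler characteristics versus the ranks}

The aim of this section is the following precise form of Theorem \ref{thm2}.

\begin{thm}\label{main}
Let $X$, $H$, and $A$ be as in Theorem \ref{thm2}, and suppose that $\sigma>e$. Then $\eps(A)\ge\eta$ for some $\eta>0$ which depends only on the numerical data of $(X,H)$.
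\end{thm}

Extension of the base field does not change the numerical data. By Lemma \ref{change} (1) we may therefore assume that the base field $k$ is algebraically closed, and we keep the notation of Section 3. The ring $A$ is the completion of $R$ at $R_+$, a normal local domain of dimension three. Set $I_n=\prod_{j\ge n}R_j$, so that $I_1=\m$ and $\bigoplus_nI_n/I_{n+1}=R$.

Since $H$ is globally generated, $R_1$ generates an $R_+$-primary ideal. We call an ideal $Q=(a_1,a_2,a_3)\subseteq\m$ {\em linear} if the components of degree one of $a_1,a_2,a_3$ form a system of parameters of $R$. In this case $I_{n+1}=QI_n$ for $n\gg0$, by completeness. Hence $Q^n\subseteq\m^n\subseteq I_n\subseteq Q^{n-c}$ for some $c$ and all $n\ge c$. Thus $Q$ is a parameter ideal and a reduction of $\m$, and $\e_Q^0(A)=e$.

For an $A$-module $U$ we set $G(U)=\bigoplus_{n\ge0}I_nU/I_{n+1}U$. This is a graded $R$-module generated by $G(U)_0=U/\m U$. The inclusions above show that $\ell_A(U/I_nU)=e\rank_A(U)\,n^3/6+O(n^2)$, so $\rank_RG(U)=\rank_AU$.

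We prepare three lemmas. The first reduces the problem to linear ideals.

\begin{lem}\label{linear}
For every $A$-module $M$ and every parameter ideal $Q$ there is a linear ideal $Q'$ with $\chi_1(Q';M)\le\chi_1(Q;M)$.
\end{lem}

\begin{proof}
Write $Q=(a_1,a_2,a_3)$, and let $\overline a_i$ be the component of degree one of $a_i$. We change the generators one at a time. Suppose that $\overline a_1,\ldots,\overline a_{i-1}$ is part of a system of parameters of $R$, and choose $z\in R_1$ outside the minimal primes of $(\overline a_1,\ldots,\overline a_{i-1})$. For all but finitely many $\lambda\in k$, the form $\overline a_i+\lambda z$ also lies outside these primes.

Let $\q$ be generated by the two elements $a_j$ with $j\ne i$, and let $L$ and the primes $\p$ be as in Lemma \ref{formula}. As $\dim_kL<\infty$, we have $\ell_A((0):_L(a_i+\lambda z))\le\ell_A((0):_La_i)$ for all but finitely many $\lambda$. The function $v(x)=\ell_A(A/[\p+(x)])$ is the valuation of the normalization of $A/\p$, so $v(a_i+\lambda z)\le v(a_i)<\infty$ for all but at most one $\lambda$. Hence, for general $\lambda$, replacing $a_i$ by $a_i+\lambda z$ gives a system of parameters, and by Lemma \ref{formula} it does not increase $\chi_1$.
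\end{proof}

Let $M$ be an $A$-module of rank $r>0$. For an integer $N\ge1$, a real number $\vartheta>0$, and a submodule $U\subseteq M$ of finite colength, we set
$$D_N(U)=\frac{\ell_A(M/I_NU)-r\,\ell_A(A/I_N)}{\rho_N},\qquad
\Psi_{N,\vartheta}(U)=\vartheta D_N(U)-\ell_A(M/U).$$
By \eqref{free} we have $\Psi_{N,\vartheta}(M)\ge0$. We shall estimate the maximum of $\Psi_{N,\vartheta}$ in two ways. The upper bound uses that $\chi_1$ is small, and it involves the function
$$\Omega(\vartheta)=\left(\kappa+\frac32\right)\vartheta+\sum_{j\ge0}\left[\vartheta-e\binom{j+2}{2}\right]_+.$$

\begin{lem}\label{upper}
Let $\vartheta>0$. For each sufficiently large $N$ there is $\eta>0$ with the following property. If $M$ has rank $r>0$ and $\chi_1(Q;M)\le\eta r$ for some linear ideal $Q$, then
$$\Psi_{N,\vartheta}(U)\le(\Omega(\vartheta)+1)\,r$$
for all $U\subseteq M$ of finite colength.
\end{lem}

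\begin{proof}
We have $\ell_A(M/QM)\le(e+\eta)r$ and $Q^NU\subseteq I_NU$. By Lemma \ref{macaulay}, $\Psi_{N,\vartheta}(U)/r$ is at most
\begin{equation}\label{omegaN}
\vartheta\,\frac{(e+\eta)\binom{N+2}{3}-\ell_A(A/I_N)}{\rho_N}
+(e+\eta)\sum_{j\ge0}\left[\frac{\vartheta}{\rho_N}\binom{j+N+2}{2}-\binom{j+2}{2}\right]_+.
\end{equation}
Note that $\binom{j+N+2}{2}\le2\binom{j+2}{2}+N^2$. If $N$ is so large that $\rho_N\ge\max\{4\vartheta,N^2/3\}$, the expression in brackets is therefore at most $3\vartheta-\frac12\binom{j+2}{2}$. So the nonzero terms of the sum lie in a finite range of $j$ independent of $N$.

By \eqref{rho}, $\binom{j+N+2}{2}/\rho_N\to1/e$ for each $j$, and
$$\ell_A(A/I_N)=\frac e6N^3-\frac e2\left(\kappa+\frac12\right)N^2+O(N).$$
Hence the value of \eqref{omegaN} at $\eta=0$ tends to $\Omega(\vartheta)$ as $N\to\infty$. For fixed large $N$, \eqref{omegaN} is continuous in $\eta$, and the assertion follows.
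\end{proof}

The lower bound comes from Section 3 and holds for every module.

\begin{lem}\label{lower}
Let $t>t_0$. There is a sequence $\zeta_N(t)\ge0$, tending to zero as $N\to\infty$, with the following property. Let $M$ have rank $r>0$, and suppose that $U$ maximizes $\Psi_{N,\theta(t)}$ among the submodules of $M$ of finite colength. Then there is a submodule $U'$ of finite colength with
$$\Psi_{N,\theta(t+1)}(U')\ge\Psi_{N,\theta(t)}(U)+(t+1)\Delta(t)\,r-\zeta_N(t)\,\nu_A(U).$$
\end{lem}

\begin{proof}
Set $G=G(U)$ and $w=\nu_A(U)=\dim_kG_0$. For a subspace $W\subseteq G_0$ let $U_W$ be its preimage in $U$. Since $(G/RW)_N=I_NU/(I_NU_W+I_{N+1}U)$, inequality \eqref{free} gives
$$\ell_A(I_NU/I_NU_W)\ge\rho_N\rank_R(G/RW).$$
Therefore, for every $\vartheta>0$,
\begin{equation}\label{modify}
\Psi_{N,\vartheta}(U_W)\ge\Psi_{N,\vartheta}(U)+\vartheta\rank_R(G/RW)-\dim_k(G_0/W).
\end{equation}
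Taking $\vartheta=\theta(t)$, we see from the maximality of $U$ that $\gamma_G(t)=0$. Next take $\vartheta=\theta(t+1)$, choose $W$ attaining $\gamma_G(t+1)$, and set $U'=U_W$. With $z=(t+1)r-\gamma_G(t+1)/\Delta(t)$, inequality \eqref{modify} gives
\begin{align*}
\Psi_{N,\theta(t+1)}(U')&\ge\Psi_{N,\theta(t)}(U)+\Delta(t)D_N(U)+\gamma_G(t+1)\\
&=\Psi_{N,\theta(t)}(U)+(t+1)\Delta(t)\,r+\Delta(t)\,(D_N(U)-z).
\end{align*}
By Proposition \ref{growth},
$$\rho_ND_N(U)\ge\sum_{n=0}^{N-1}(\dim_kG_n-r\rho_n)\ge e\binom N2z-CNw.$$
Since $r\le w$, we have $|z|\le C'w$ with $C'=t+1+\theta(t+1)/\Delta(t)$. So the required inequality holds with
$$\zeta_N(t)=\Delta(t)\left(C'\left|\frac{e}{\rho_N}\binom N2-1\right|+\frac{CN}{\rho_N}\right),$$
which tends to zero by \eqref{rho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Set $\beta=(\sigma-e)/8>0$. For integers $n\ge0$ set
$$\tau_n=n+\kappa+\frac32,\qquad\theta_n=\theta(\tau_n)=e\binom{n+2}{2}-\beta.$$
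Choose $n_0\ge1$ with $\tau_{n_0}>t_0$ and $e(n_0+1)\ge\beta$. For $n\ge n_0$ we have $e\binom{n+1}{2}\le\theta_n<e\binom{n+2}{2}$. Hence $\Omega(\theta_n)=\tau_n\theta_n-e\binom{n+2}{3}$, and
\begin{equation}\label{step}
\Omega(\theta_{n+1})-\Omega(\theta_n)=(\tau_n+1)\Delta(\tau_n)-\beta.
\end{equation}

We choose the remaining constants in the following order.
\begin{itemize}
\item[(a)] Choose an integer $n_1>n_0$ with $(n_1-n_0)\beta/2>\Omega(\theta_{n_0})+1$. Below, $n$ ranges over $n_0\le n\le n_1$.
\item[(b)] Choose $B>0$ with $B\ge\Omega(2\theta_n)+1$ for all $n$.
\item[(c)] Choose $N$ so large that, for all $n$, Lemma \ref{upper} applies to $\vartheta=\theta_n$ and to $\vartheta=2\theta_n$, and $(e+1+3B)\,\zeta_N(\tau_n)\le\beta/2$.
\item[(d)] Choose $0<\eta\le1$ as in Lemma \ref{upper} for this $N$ and these finitely many $\vartheta$.
\end{itemize}
All these choices depend only on the numerical data.

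Suppose that $\eps(A)<\eta$. By Lemma \ref{linear} there are a module $M$ of rank $r>0$ and a linear ideal $Q$ with $\chi_1(Q;M)\le\eta r$. If $\Psi_{N,\theta_n}(U)\ge0$, then Lemma \ref{upper} gives
\begin{equation}\label{colength}
\ell_A(M/U)\le\ell_A(M/U)+2\Psi_{N,\theta_n}(U)=\Psi_{N,2\theta_n}(U)\le Br.
\end{equation}
For such $U$ the integers $\ell_A(M/U)$ and $\rho_ND_N(U)$ are therefore bounded. As $\Psi_{N,\theta_n}(M)\ge0$, the function $\Psi_{N,\theta_n}$ attains a non-negative maximum at some $U_n$. The exact sequence $\rmH_1(Q;M/U_n)\to U_n/QU_n\to M/QM$ and \eqref{colength} show that
$$\nu_A(U_n)\le\ell_A(M/QM)+3\,\ell_A(M/U_n)\le(e+1+3B)\,r.$$

Set $v_n=\Psi_{N,\theta_n}(U_n)/r-\Omega(\theta_n)$. By Lemma \ref{lower}, condition (c), and \eqref{step}, we have $v_{n+1}\ge v_n+\beta/2$ for $n_0\le n<n_1$. Since $v_{n_0}\ge-\Omega(\theta_{n_0})$, condition (a) gives $v_{n_1}>1$. This contradicts Lemma \ref{upper}. Hence $\eps(A)\ge\eta$.
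\end{proof}

The construction of Kodaira \cite{K} and Atiyah \cite{A} provides surfaces to which the theorem applies.

\begin{ex}\label{surface}
Let $k$ be an algebraically closed field of characteristic zero, let $g\ge2$, and set $m=2^{2g}$. There are a smooth connected projective surface $X$ over $k$ and an ample, globally generated divisor $H$ with
$$K_X^2-8\chi(\calO_X)=(g-1)m^2\quad\text{and}\quad H^2=16m^2.$$
Hence the hypothesis of Theorem \ref{thm2} holds if $g\ge18$.
\end{ex}

\begin{proof}
Let $C_0$ be a hyperelliptic curve of genus $g$, and let $f:C\to C_0$ be its maximal connected abelian \'etale cover of exponent two. Then $\deg f=m$, and $f^*$ is zero on the \'etale cohomology groups $\rmH^1(C_0,\Z/2)$ and $\rmH^2(C_0,\Z/2)$. By the K\"unneth formula, $(f\times f)^*$ is zero on $\rmH^2(C_0\times C_0,\Z/2)$.

Let $\Gamma\subseteq Y=C\times C$ be the preimage of the diagonal of $C_0\times C_0$. It is a smooth curve with $\Gamma^2=(2-2g)m^2$. Its class modulo two vanishes, so the Kummer sequence gives a divisor $L$ with $\Gamma\sim2L$. Let $X\to Y$ be the corresponding double cover branched along $\Gamma$. It is smooth and connected, and
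$$K_X^2=2(K_Y+L)^2,\qquad\chi(\calO_X)=2\chi(\calO_Y)+\tfrac12L\cdot(K_Y+L)$$
by \cite[Section V.22]{BHPV}. Since $K_Y^2=8\chi(\calO_Y)$ for a product of curves, we get
$$K_X^2-8\chi(\calO_X)=-2L^2=(g-1)m^2.$$
The composite $X\to Y\to C_0\times C_0\to\mathbb P^1\times\mathbb P^1$ is finite of degree $8m^2$. The pullback $H$ of $\calO(1,1)$ is therefore ample and globally generated, with $H^2=16m^2$.
\end{proof}

\section{Higher dimensions and mixed characteristic}

In this section we deduce Theorem \ref{thm1} by placing the cone of Section 4 along a regular closed subscheme.

\begin{proof}[Proof of Theorem \ref{thm1}]
If $\operatorname{char}k=0$, set $V=k$ and take $(X,H)$ as in Example \ref{surface} with $g=18$. If $\operatorname{char}k>0$, take such a pair over an algebraic closure of the fraction field of the Witt ring $W(k)$. It is defined over a finite extension of that fraction field, and we let $V$ be the integral closure of $W(k)$ in this extension. Then $V$ is a complete discrete valuation ring of characteristic zero with residue field $k$.

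In both cases let $\Lambda$ be a formal power series ring over $V$ with $\dim\Lambda=d-3$, which is possible by the assumption on $d$. Let $K$ be the fraction field of $\Lambda$, and let $R$ be the section ring of $(X,H)$ over $K$. Choose a system of parameters $x,y,z\in R_1$, and let $\calR$ be the integral closure of $\Lambda[x,y,z]$ in $R$. Since $R$ is normal and $\operatorname{char}K=0$, the ring $\calR$ is a graded normal domain, module-finite over $\Lambda[x,y,z]$. It satisfies $\calR_0=\Lambda$ and $K\otimes_\Lambda\calR=R$.

Let $A=\prod_{n\ge0}\calR_n$ be the completion of $\calR$ at its graded maximal ideal. As $\calR$ is excellent, $A$ is a normal domain. It has characteristic zero, dimension $d$, and residue field $k$. Set $\p=\calR_+A$. Then $A/\p^n=\calR/(\calR_+)^n$ for all $n$. So $A/\p=\Lambda$ is regular, and the completion of $A_\p$ is $\prod_{n\ge0}R_n$. By Lemma \ref{change} and Theorem \ref{main},
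$$\eps:=\eps(A)\ge\eps(A_\p)\ge\eps\Big(\prod_{n\ge0}R_n\Big)>0.$$

For every module $M$ and every parameter ideal $Q$ we now have
$$\nu_A(M)\le\ell_A(M/QM)=\chi_1(Q;M)+\e_Q^0(A)\rank_AM\le\big(1+\e_Q^0(A)/\eps\big)\chi_1(Q;M),$$
which proves (i). For (ii), apply \eqref{hdeg} to a minimal reduction $Q$ of $I$.
\end{proof}

The gap between colength and multiplicity multiplies under tensor products. So one cannot even ask for modules whose colength is within a universal factor of their multiplicity.

\begin{cor}\label{exp}
Let $k$ be an algebraically closed field of characteristic zero. There is a real number $c>1$ with the following property. For each $m\ge1$ there are a complete normal local domain $(A,\m)$ of dimension $3m$ with residue field $k$ and a minimal reduction $Q$ of $\m$ such that
$$\hdeg_\m(M)\ge\ell_A(M/QM)\ge c^m\,\e_\m^0(M)$$
for all $A$-modules $M$ of positive rank.
\end{cor}

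\begin{proof}
Take $(X,H)$ as in Example \ref{surface} with $g=18$. Let $R$ be its section ring, let $\eta$ be as in Theorem \ref{main}, and fix a system of parameters in $R_1$. For a field $K\supseteq k$ let $A_{m,K}$ be the completion of $K\otimes_kR^{\otimes m}$ at its graded maximal ideal. This is a normal domain. The $m$ copies of the chosen parameters generate a reduction $Q_m$ of its maximal ideal, of multiplicity $e^m$. We show by induction on $m$ that, for all $K$ and all $A_{m,K}$-modules $M$,
$$\ell(M/Q_mM)\ge(e+\eta)^m\rank M.$$

The case $m=1$ is Theorem \ref{main}. Let $m\ge2$. Let $\p$ be the prime generated by the elements of positive degree in the first $m-1$ factors, and let $A'\cong A_{1,K}$ be the subring given by the last factor. Then $A_{m,K}/\p=A'$, and the completion of $(A_{m,K})_\p$ is $A_{m-1,K'}$, where $K'$ is the fraction field of $A'$. The module $\overline M=M/Q_{m-1}M$ is finitely generated over $A'$, and by induction
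$$\rank_{A'}\overline M=\ell(\overline M_\p)\ge(e+\eta)^{m-1}\rank M.$$
The case $m=1$, applied to $\overline M$, completes the induction.

Now take $A=A_{m,k}$, $Q=Q_m$, and $c=1+\eta/e$. The inequality for $\hdeg_\m(M)=\hdeg_Q(M)$ is \eqref{hdeg}.
\end{proof}

A weakly lim Cohen-Macaulay sequence is called {\em weakly lim Ulrich} if $\e_\m^0(M_n)/\nu_A(M_n)\to1$. Ma \cite{Ma} constructed such sequences over all standard graded domains over infinite $F$-finite fields, localized at the graded maximal ideal. Yhee \cite{Y} gave local domains which have none. In characteristic zero they can fail to exist in the standard graded case as well.

\begin{cor}\label{standard}
Over every algebraically closed field $k$ of characteristic zero there is a standard graded domain of dimension three whose localization at the graded maximal ideal has no weakly lim Cohen-Macaulay sequence, and hence no weakly lim Ulrich sequence.
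\end{cor}

\begin{proof}
Let $R$ and $\eta$ be as in the preceding proof. Write $R=k[f_1,\ldots,f_s]$ with $f_i$ homogeneous of degree $n_i>0$. The graded ring
$$R[T_1,\ldots,T_s]/(T_i^{n_i}-f_i\mid 1\le i\le s),\qquad\deg T_i=1,$$
is finite and free over $R$, and it is generated over $k$ by the $T_i$. Its quotient $R'$ by a minimal prime is a standard graded domain which is a module-finite extension of $R$.

Let $Q$ be generated by a system of parameters in $R_1$, and let $M$ be a module of dimension three over the localization of $R'$. The completion of $M$ is finitely generated over the completion of $R$. So Theorem \ref{main} gives $\chi_1(Q;M)\ge(\eta/e)\,\e_Q^0(M)$, whence $\nu(M)\le\ell(M/QM)\le(1+e/\eta)\,\chi_1(Q;M)$.
\end{proof}

\end{document}
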